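\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\Jc}{\mathcal{J}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Ber}{Ber}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Mp}{Mp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sch}{Sch}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
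\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Holomorphic functions and automorphisms\\ of the supermoduli space of super Riemann surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the holomorphic functions, vector fields and automorphisms of the supermoduli space $\M_g$ in every genus $g\ge3$. Neither component has a nonzero vector field or a nontrivial automorphism, which is the super analogue of Royden's theorem. Functions on the odd component are constant. Functions on the even component form a three-dimensional algebra, spanned by $1$ and two nilpotent functions given by the theta series of the lattices $\Z^{11}$ and $\Z^3\oplus E_8$.
\end{abstract}

\tableofcontents

\section{Introduction}

The supermoduli space $\M_g$ of super Riemann surfaces of genus $g$ is the domain of integration of superstring perturbation theory \cite{witten-notes}. It is a smooth Deligne--Mumford superstack of dimension $(3g-3\,|\,2g-2)$ with two components $\M_g^\pm$, whose reduced spaces are the moduli stacks $\Sc_g^\pm$ of even and odd spin curves \cite{CV,FKP}. In genus zero, with Ramond punctures, Ott and Voronov \cite{OV} presented the supermoduli space as an explicit quotient. There, as in genus two, the reduced space has an affine coarse space, so functions and vector fields are plentiful. From genus three on, the odd directions are constrained globally.

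Work on this global geometry has centered on projectedness. Donagi and Witten \cite{DW} proved that $\M_g$ is not projected for $g\ge5$. Their result was extended to Ramond punctures \cite{DO}, to the compactification \cite{CN}, to the even component in genus four \cite{DN}, and finally to all $g\ge3$ by Corr\^ea, Donagi and Noja \cite{CDN}. These theorems concern the second order in the odd moduli. We study two questions that involve all orders. What are the holomorphic functions on $\M_g$, and what are its automorphisms?

For the ordinary moduli space with $g\ge3$, functions are constant because the Satake boundary has codimension at least two, and automorphisms are trivial by Royden's theorem \cite{royden}. Neither argument sees the odd directions. Indeed, super Teichm\"uller space is split and has an infinite-dimensional automorphism group. The first question also bears on the superstring measure, since holomorphy determines the super Mumford form \cite{voronov} only up to an invertible function; cf.\ \cite{witten-measures} for low genus.

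We prove that for every $g\ge3$
\begin{gather*}
H^0(\M_g^+,\Oc)=\C\oplus\C\,\theta^{11}\oplus\C\,\theta^3\Theta_{E_8},\qquad H^0(\M_g^-,\Oc)=\C,\\
H^0(\M_g^\pm,\Tc_{\M_g})=0,\qquad \operatorname{Aut}(\M_g^\pm)=1
\end{gather*}
(Theorems \ref{functions} and \ref{royden}). Here $\theta$ is the theta constant of the spin structure, $\Theta_{E_8}$ is the theta series of $E_8$, and the two nonconstant functions have top degree in the odd moduli. Their existence follows quickly from the Mumford isomorphisms, and the difficulty is to show that there is nothing else. They also make Royden's theorem fail on the even component once a puncture is added (Corollary \ref{punctured}).

The proof runs as follows. After filtering by the odd moduli, we must find all sections of $\Lambda^kF$, $\Lambda^kF\otimes T$ and $\Lambda^kF\otimes F^\vee$ on $\Sc_g$, where $F$ is the odd cotangent bundle and $T$ the even tangent bundle. Section \ref{spin} bounds the poles of such a section at the boundary. We then expand it around the curves made of a rational curve and $g$ elliptic tails. The leading coefficient is a rational function of the attaching points. If it has no pole when an odd tail meets an even tail, a degree count on $\mathbb P^1$ shows that the section is determined by its behavior on one boundary divisor (Theorem \ref{nocusp}). Induction on the genus then applies.

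The collision of two tails takes place in genus two. Section \ref{genustwo} shows that a pole would produce a vector-valued Siegel modular form of low weight, and Section \ref{siegel} shows that these forms do not exist. The hardest case is weight $\Sym^j\otimes\det^{3/2}$, where a nonzero form would yield an even unimodular lattice of rank four and nonzero signature. This step uses the description of the discrete spectrum of $\Mp_4$ by Gan and Ichino \cite{GI1,GI2}, which rests on Arthur's classification \cite{arthur}. The exact multiplier matters: the classification of sections fails on finite covers of $\Sc_g$ (Remark \ref{covers}).

Several ingredients have precedents. Curves with $g$ elliptic tails were used by Eisenbud and Harris \cite{EH}, and expansions of modular forms along products appear in \cite{CvdG,GSM}. The use of Jacobi forms in weight one is due to Ibukiyama and Skoruppa \cite{IS}. The extension of vector bundles in Lemma \ref{fiber} is used in \cite{DW,CDN} to detect the primary obstruction, and in \cite{CDN} also to exclude a boundary pole. We use the nonvanishing of that obstruction only to rule out rescaling of the odd moduli.

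\section{Notation and Conventions}

We work over $\C$. Automorphisms of stacks are taken up to $2$-isomorphism. Sections are algebraic unless they are called holomorphic.

If a vector bundle on an irreducible base is filtered by subbundles, a nonzero meromorphic section has a nonzero image in the graded piece belonging to the smallest subbundle that contains it. We call this image its \emph{symbol}. Along any subvariety, the symbol vanishes to at least the same order as the section.

\section{Spin Curves}\label{spin}

Let $\Sc_{g,n}$ be the stack of smooth $n$-pointed spin curves $(C,p_1,\dots,p_n,\Lc)$, where $\Lc^2\cong\omega_C$. Let $\Sc^c_{g,n}$ be the locus of compact type in its compactification by torsion-free sheaves \cite{jarvis,FKP}. This is a smooth stack whose boundary $\Delta$ is a divisor with normal crossings. On a curve of compact type, $\Lc$ is the direct sum of spin structures on the components, so each component contributes an automorphism $-1$. A node is smoothed by $z_1z_2=\epsilon^2$, where $\epsilon$ is a local equation of the corresponding branch of $\Delta$.

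We write $E$ for the Hodge bundle, $\lambda=\det E$, and $T$ for the logarithmic tangent bundle of $\Sc^c_{g,n}$. The bundles $L_i$ and $F$ have fibers
\[
L_i=\Lc|_{p_i},\qquad F=H^0\big(C,\omega_C\otimes\Lc(\textstyle\sum p_i)\big).
\]
The bundle $F$ has rank $2g-2+n$ and is the odd cotangent bundle of supermoduli space. Thus, if $\Jc$ is the ideal generated by the odd functions,
\begin{equation}\label{graded}
\Jc^k/\Jc^{k+1}=\Lambda^kF,\qquad \Jc^k\Tc_{\M}/\Jc^{k+1}\Tc_{\M}=\Lambda^kF\otimes(T\oplus F^\vee).
\end{equation}

\begin{definition}
A \emph{standard bundle} is a bundle $\Lambda^kF\otimes\Tc$ with $\Tc\in\{\Oc,T,F^\vee\}$. Its \emph{degree} is $k-1$ if $\Tc=F^\vee$, and $k$ otherwise.
\end{definition}

A standard bundle of odd degree has no sections, because of the automorphism $-1$ of $\Lc$. We write $\mathsf e$ for the identity in $F\otimes F^\vee$.

\subsubsection*{Gluing and forgetting}

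Each boundary divisor of $\Sc^c_g$ is the image of a component of $\Sc^c_{g_1,1}\times\Sc^c_{g_2,1}$. We call the two factors its \emph{sides}. On this product we have
\begin{equation}\label{glue}
F=F_1\oplus F_2,\qquad 0\to\Oc\cdot\epsilon\partial_\epsilon\to T\to T_1\oplus T_2\to0,
\end{equation}
where $F_i$ and $T_i$ come from the sides. The conormal bundle is $L\boxtimes L$ \cite[Theorem C]{FKP}. Deeper strata are described in the same way. If $\pi$ forgets a marked point $p$ and $L=\Lc|_p$, then
\begin{equation}\label{forget}
0\to\pi^*F\to F\xrightarrow{\operatorname{Res}_p}L\to0,\qquad 0\to L^{-2}\to T\to\pi^*T\to0 .
\end{equation}

\begin{lemma}\label{fiber}
Let $(C,\Lc)$ be a smooth spin curve of genus $\gamma\ge2$, and put $F_C=H^0(C,\Lc^3)$. Restrict the bundles on $\Sc_{\gamma,1}$ to the fiber $C$ of $\pi$.
\begin{enumerate}
\item[(a)] We have $H^0(T)=H^0(F^\vee)=0$, and every endomorphism of $F$ is a scalar.
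\item[(b)] If $n<0$ and $H^0(\Lambda^kF\otimes\Tc\otimes\Lc^n)\ne0$, then $n=-1$, $k=2\gamma-1$ and $\Tc=\Oc$.
\item[(c)] If $H^0(\Lc)=0$, then
\[
H^0(\Lambda^kF)=\Lambda^kF_C,\qquad H^0(\Lambda^kF\otimes T)=0,\qquad H^0(\Lambda^kF\otimes F^\vee)=\Lambda^{k-1}F_C\wedge\mathsf e .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal U_c$ be the bundle on $C$ with fiber $H^1(C,\Lc^{-c}(-p))$ at $p$. Then $F^\vee=\mathcal U_1$ and $T=\mathcal U_2$. Restriction to the diagonal of $C\times C$ shows that
\begin{equation}\label{univ}
0\to\Lc^{-c}\to\mathcal U_c\to H^1(\Lc^{-c})\otimes\Oc\to0
\end{equation}
is the universal extension: its connecting map is the identity. We also have
\begin{equation}\label{wedge}
0\to\Lambda^kF_C\otimes\Oc\to\Lambda^kF\to\Lambda^{k-1}F_C\otimes\Lc\to0 .
\end{equation}

(a) The vanishing follows from \eqref{univ}. The obstruction to lifting $h\in H^0(\Lc)$ to $F$ is the multiplication map $h\colon H^0(\omega_C)\to F_C$, so $H^0(F)=F_C$. An endomorphism therefore preserves $F_C\otimes\Oc$. It acts on $\Lc$ by a scalar, and by universality it acts on $F_C$ by the same scalar. Since $H^0(\Lc^{-1})=0$, it equals that scalar.

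(b) For $n\le-2$, all graded pieces have negative degree. By \eqref{wedge}, $H^0(\Lambda^kF\otimes\Lc^{-1})$ consists of those $\sigma\in\Lambda^{k-1}F_C$ with $\sigma\wedge F_C=0$, so it vanishes unless $k=2\gamma-1$. By \eqref{univ}, this remains true after tensoring with $\Tc$. For $k=2\gamma-1$ the bundle $\Lambda^kF\otimes\Lc^{-1}$ is trivial, and (a) forces $\Tc=\Oc$.

(c) The first formula follows from \eqref{wedge}. Tensor \eqref{univ} with $\Lambda^kF$. The connecting map is then the natural map $H^1(\Lambda^kF_C\otimes\Lc^{-c})\to H^1(\Lambda^kF\otimes\Lc^{-c})$. Computing its kernel from \eqref{wedge} gives
\[
h^0(\Lambda^kF\otimes\mathcal U_c)=\dim\Lambda^{k-1}F_C\cdot h^0(\Lc^{1-c}).
\]
For $c=2$ this is zero. For $c=1$, the injective map $\sigma\mapsto\sigma\wedge\mathsf e$ accounts for all sections.
\end{proof}

\subsubsection*{Poles at the boundary}

\begin{proposition}\label{poles}
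Let $g\ge3$, and let $\sigma$ be a holomorphic section of a standard bundle $\Lambda^kF\otimes\Tc$ on $\Sc_g^\pm$. Then $\sigma$ is algebraic and has at most simple poles along $\Delta$.

Along a boundary divisor, and for each side with $g_i\ge2$, the polar coefficient of $\sigma$ has top degree in $F_i$. If $\Tc=T$ or $F^\vee$, it is also annihilated by the projection of $\Tc$ to $T_i$ or $F_i^\vee$. In particular, $\sigma$ is regular on $\Sc_g^{\pm,c}$ if $k<2g-3$.
\end{proposition}

\begin{proof}
We may assume that the degree is even. The bundle then descends to a smooth variety after adding a level structure. Normalizing the Satake compactification in this variety gives a normal projective variety with boundary of codimension at least two. Extend the bundle to a reflexive sheaf on it. Hartogs extension and GAGA show that $\sigma$ is algebraic.

If $\sigma$ has order $n$ along a boundary divisor, its leading coefficient is a nonzero section of $\Lambda^kF\otimes\Tc\otimes(L\boxtimes L)^n$ on $\Sc_{g_1,1}\times\Sc_{g_2,1}$. At least one side has genus $\ge2$. Move the node on such a side, and apply \eqref{glue} and Lemma \ref{fiber}(b).
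\end{proof}

\section{Siegel Modular Forms}\label{siegel}

Write points of the Siegel upper half-space $\HH_2$ as $\tau=\left(\begin{smallmatrix}\tau_1&\tau_{12}\\\tau_{12}&\tau_2\end{smallmatrix}\right)$. Let $D\subset\HH_2$ be the union of the $\Sp_4(\Z)$-translates of $\{\tau_{12}=0\}$. It is the divisor of the product $\chi_5$ of the ten even theta constants, a form of weight $5$. Weight $(j,k)$ means $\Sym^j\otimes\det^k$.

Holomorphic forms of weight $(j,k)$ with $k<0$ and a multiplier of finite order vanish \cite{freitag}. Dividing by $\chi_5$, we obtain:
\begin{equation}\label{chi5}
\text{a form of weight $(j,k)$ with $k<5$ that vanishes on $D$ is zero.}
\end{equation}

Let $\delta$ be a theta characteristic that is odd in the first variable and even in the second, and let $\Gamma\subset\Sp_4(\Z)$ be its stabilizer. It contains $\Gamma(2)$ and $\SL_2(\Z)\times1$, and it is transitive on the components of $D$. The gradient
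\[
G(\tau)=\operatorname{grad}_z\theta[\delta](\tau,z)|_{z=0}
\]
is a nowhere vanishing form of weight $(1,\frac12)$ for $\Gamma$, with a multiplier. It spans a line subbundle of $E$, which we denote by $N^2$. Sections of $\Sym^jE\otimes\lambda^k\otimes N^{2s}$ on $[\HH_2/\Gamma]$ are thus forms of weight $(j,k-\frac s2)$ with a definite multiplier.

\begin{theorem}\label{vanishing}
On $[\HH_2/\Gamma]$, the following bundles have no nonzero holomorphic sections:
\begin{enumerate}
\item[(a)] $\Sym^jE\otimes\lambda^k$, for $k\le1$ and $(j,k)\ne(0,0)$;
\item[(b)] $\Sym^jE\otimes\lambda^k\otimes N^2$, for $k\le2$ and all $j\ge0$.
\end{enumerate}
\end{theorem}

The case $k=2$ of (b) needs two preliminaries. We use the standard additive character of $\mathbb A/\Q$. For a quadratic space $U$, we realize the Weil representation of $\Mp_4$ on the Schwartz space $\Sch(U^2)$.

\begin{theorem}[Gan--Ichino \cite{GI1,GI2}]\label{GI}
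Let $\Pi$ be an irreducible summand of the genuine discrete spectrum of $\Mp_4$ over $\Q$. Its local components lie in the local packets of an elliptic $A$-parameter $\phi$, and $\Pi_\infty$ has the infinitesimal character of $\phi$. One of the following holds, where $\chi,\chi'$ are quadratic characters and $\rho$ is cuspidal on $\mathrm{GL}_2$.
\begin{enumerate}
\item[(i)] The parameter $\phi$ is generic, and $\Pi_\infty$ has an almost tempered $L$-parameter.
\item[(ii)] The parameter $\phi$ is $\chi\boxtimes S_4$, or $\rho\boxtimes S_2$, or $(\chi\boxtimes S_2)\oplus(\chi'\boxtimes S_2)$.
\item[(iii)] The parameter $\phi=\rho\oplus(\chi\boxtimes S_2)$ is of Saito--Kurokawa type. Then there is $d\in\Q^\times$ such that each $\Pi_p$ is a theta lift from a ternary quadratic space $V_p$ of determinant $d$. In particular, $\Pi_p$ is a quotient of $\Sch(V_p^2)$.
\end{enumerate}
\end{theorem}

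\begin{lemma}\label{lattice}
Let $(U,q)$ be a four-dimensional quadratic space over $\Q_p$. If $\Sch(U^2)$ has a nonzero $\Sp_4(\Z_p)$-invariant vector, then $U$ contains a self-dual lattice on which $q$ is integral.
\end{lemma}

\begin{proof}
It suffices to find such a lattice in the anisotropic kernel $U_0$, and we may assume $U_0\ne0$. We claim that $\Sch(U_0)$ has a nonzero $\SL_2(\Z_p)$-invariant vector. If $U=U_0$, restrict to $\SL_2\times1$, which acts on one factor of $\Sch(U_0^2)=\Sch(U_0)\otimes\Sch(U_0)$. Otherwise $U$ is the sum of $U_0$ and one hyperbolic plane. A partial Fourier transform identifies $\Sch(U^2)$ with $\Sch(\Q_p^4)\otimes\Sch(U_0^2)$, where $\Sp_4$ acts linearly on $\Q_p^4$. The invariant vector has a nonzero value at some $w\ne0$. The stabilizer of $w$ in $\Sp_4(\Z_p)$ contains a conjugate of $\SL_2(\Z_p)\times1$, and the claim follows as before.

Since $U_0$ is anisotropic, $M=\{x\in U_0:q(x)\in\Z_p\}$ is a lattice, and $M\subset M^\vee$. An invariant function is supported on $M$ and is proportional to its own Fourier transform. It is therefore invariant under translation by $M^\vee$, so $M^\vee=M$.
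\end{proof}

\begin{proof}[Proof of Theorem \ref{vanishing}]
(a) Let $f\ne0$ be a section. In the standard frame $e_1,e_2$ of $E$, let $f_2$ be its coefficient of $e_2^j$. The span of the values of $f$ is stable under a finite-index subgroup of the Levi subgroup $\SL_2(\Z)$, so $f_2\ne0$. For the same reason, the constant Fourier coefficient of $f$ vanishes if $j>0$. Expand
\[
f_2=\sum_{m\ge0}\phi_m(\tau_1,\tau_{12})\,e^{\pi i m\tau_2}.
\]
Each $\phi_m(\tau_1,2z)$ is a holomorphic Jacobi form of weight $k$ and index $2m$ for the full modular group. For $k\le0$ such forms are constants of weight zero. For $k=1$ they vanish by Skoruppa's theorem \cite[Theorem 5.7]{EZ}. Hence $(j,k)=(0,0)$.

(b) For $k\le1$, apply (a) to the inclusion $\Sym^jE\otimes N^2\subset\Sym^{j+1}E$. For $k=2$, write a nonzero section as $f\otimes G$, where $f$ has weight $(j,\frac32)$.

On $\tau_{12}=0$, the form $G$ is a multiple of $\eta(\tau_1)^3e_1$. There the components of $f\otimes G$ are, in $\tau_1$, cusp forms for $\SL_2(\Z)$ of weight at most $j+3$. By \eqref{chi5} they are not all zero, so $j\ge9$.

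Next, $f$ is square integrable. On a Siegel set with $y_1\le y_2$, where $y_i=\operatorname{Im}\tau_i$, every translate of $f$ equals $f_0(\tau_1)e_1^j+O(e^{-cy_2})$. Here $f_0$ is a cusp form, because $j>0$. The squared pointwise norm is thus $O(e^{-c'y_1}y_2^{3/2})$, while the invariant measure decays like $y_2^{-3}dy_2$.

The form $G$ is a theta series of the quadratic line $U_1=(\Q,x^2/2)$, attached to a Schwartz function $\varphi_\delta$ on the finite adeles. The six functions $\varphi_\delta$ with $\delta$ odd are linearly independent, and $K_0=\Mp_4(\widehat\Z)$ permutes the six lines they span transitively. So they span $\operatorname{Ind}_K^{K_0}\nu$, where the stabilizer $K$ acts on $\varphi_\delta$ by a character $\nu$. By strong approximation, $f$ lifts to the genuine discrete spectrum, with $K$ acting by $\nu^{-1}$. After projecting, we may assume that $f$ lies in an irreducible summand $\Pi$. Frobenius reciprocity gives
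\begin{equation}\label{fixed}
\big(\Pi_p\otimes\Sch(U_{1,p}^2)\big)^{\Sp_4(\Z_p)}\ne0\qquad\text{for every prime }p .
\end{equation}

The representation $\Pi_\infty$ has lowest weight $(j+\frac32,\frac32)$ and infinitesimal character $(j+\frac12,\frac12)$. The parameters in Theorem \ref{GI}(ii) have infinitesimal characters $(\frac32,\frac12)$, $(s+\frac12,s-\frac12)$ and $(\frac12,\frac12)$, up to order and signs. They are excluded since $j>1$. An almost tempered parameter with infinitesimal character $(j+\frac12,\frac12)$ is discrete, since its characters $z^a\bar z^b$ have $a+b\in\Z$ and $|a+b|<1$. But a lowest weight module $(k_1,k_2)$ is a discrete series only if $k_2>2$. So (i) is excluded as well, and we are in case (iii).

Since $f_2\ne0$ and $\phi_0=0$, some $\phi_m$ with $m>0$ is nonzero. Its theta components have weight $1$ and so are not all constant. Hence $f$ has a nonzero Fourier coefficient at a positive definite binary form $B$. This coefficient gives a nonzero functional on each $\Pi_p$, and so on $\Sch(V_p^2)$, on which the Siegel unipotent radical acts by the character of $B$. Thus $V_p$ represents $B$. Comparing determinants shows that $V_p\cong V\otimes\Q_p$ for all $p$, where $V=B\oplus\langle d/\det B\rangle$.

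By \eqref{fixed} and Lemma \ref{lattice}, the rational space $V\oplus U_1$ contains an even unimodular lattice. Its signature is therefore divisible by $8$. But it has dimension four and at least three positive directions, a contradiction.
\end{proof}

\section{Odd Spin Curves of Genus Two}\label{genustwo}

Consider the codimension-two stratum of $\Sc^{-,c}_{2,1}$ on which the marked point lies on a rational component joining an odd elliptic curve $C_1$ to an even one $C_2$. It has local equations $\epsilon_1=\epsilon_2=0$, where $\epsilon_i$ smooths the node on $C_i$. For a meromorphic section $s$, let $\ord s$ be the least total degree in $\epsilon_1,\epsilon_2$ occurring in its Laurent expansion. Let $\pi\colon\Sc_{2,1}^{-,c}\to\Sc_2^{-,c}$ forget the point.

\begin{lemma}\label{pullback}
Let $\Wc=\Lambda^aF\otimes\Tc$ be a standard bundle on $\Sc_2^{-,c}$. Let $s$ be a nonzero section of $\pi^*\Wc\otimes L^n$ over $\Sc_{2,1}^-$ with $\ord s\ge n$. Then $n=\ord s=0$ and $a\le1$.
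\end{lemma}

\begin{proof}
\emph{Frames.} The period map $\Sc_2^{-,c}\to[\HH_2/\Gamma]$ is a $\mu_2$-gerbe away from $D$, and $\tau_{12}$ is a unit times $\epsilon^2$. Let $N$ be the line bundle with fiber $H^0(C,\Lc)$. Squaring identifies $N^{\otimes2}$ with the subbundle $N^2\subset E$ of Section \ref{siegel}.

Near a point of $D$, choose a frame $\omega_1,\omega_2$ of $E$ on $\HH_2$ such that $\omega_1$ spans $N^2$ and $\omega_i$ is supported on $C_i$ along $D$. Write $\omega_1=h^2$, with $h$ a generator of $N$. Near the node, $\omega_i$ is a unit times $z_i\,dz_1/z_1$, where $z_i$ is the coordinate on $C_i$. So $h$ vanishes to order exactly one in $\epsilon$ along $C_2$, and
\begin{equation}\label{frame}
h\omega_1,\quad \epsilon^{-1}h\omega_2\qquad\text{form a frame of }F .
\end{equation}

Let $\mathcal A$ be $\Oc$, $\Sym^2E^\vee$ or $E^\vee$ according as $\Tc$ is $\Oc$, $T$ or $F^\vee$. Put $b=1$ in the last case and $b=0$ otherwise. Then $\Tc\subset N^{-b}\otimes\mathcal A$, and this inclusion is strict along $\Delta$ unless $\Tc=\Oc$. Away from $\Delta$, the bundle $\Wc$ equals
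\[
\Wc'=N^{a-b}\otimes\Lambda^aE\otimes\mathcal A .
\]
By \eqref{frame}, $\epsilon\Wc\subset\Wc'$, and $\Wc\subset\Wc'$ if $a=0$.

\emph{Orders.} For a smooth curve,
\[
\bigoplus_nH^0(C,\Lc^n)=\C[h,\omega_2]\oplus y\,\C[h,\omega_2],\qquad y=(\omega_1d\omega_2-\omega_2d\omega_1)/h,
\]
where $h,\omega_2,y$ have degrees $1,2,5$. Thus $s=P+yQ$, where $P$ and $Q$ are polynomials in $h,\omega_2$ with coefficients in $\Wc$. The hyperelliptic involution acts on $\Wc$ by a scalar and on the two summands by opposite scalars. Hence exactly one of $P,Q$ is nonzero.

At the marked point we have $z_i=\epsilon_i^2$ and $\epsilon=\epsilon_1\epsilon_2$, up to units. So $h,\omega_2,y$ are units times $\epsilon_1,\epsilon_2^2,\epsilon_1\epsilon_2^2$. If $u$ is the least order in $\epsilon$ of the coefficients, then $\ord s=n+2u$ when $s=P$, and $\ord s=n-2+2u$ when $s=yQ$. The hypothesis therefore says that $P$ has coefficients in $\Wc$, or that $Q$ has coefficients in $\epsilon\Wc$.

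Below we decompose tensor constructions on $E$ into summands $\Sym^lE\otimes\lambda^k$. The summands of $\mathcal A\otimes\Sym^jE$ have $k\le0$, with at most one having $k=0$. Tensoring with $\Lambda^aE$ raises $k$ by at most one.

\emph{The case $s=P$.} Write $n=2j+e$ with $e\in\{0,1\}$. Then $P$ is a section of
\[
N^r\otimes\Lambda^aE\otimes\mathcal A\otimes\Sym^jE,\qquad r=a-b+e,
\]
with at most a simple pole in $\epsilon$. The automorphism $-1$ of $\Lc$ forces $r$ to be even, so $r\in\{0,2\}$ and $P$ descends to $[\HH_2/\Gamma]$. Its order in $\epsilon$ is then even, so $P$ is holomorphic on $\HH_2$. By Theorem \ref{vanishing}, $r=0$ and $P$ is a constant section of a trivial summand.

If $j>0$, this forces $a=0$ and $\mathcal A=\Sym^jE^\vee$, with $P$ a multiple of the identity. But the identity does not have coefficients in the strictly smaller sheaf $\Tc$. So $j=0$, and then $a=b$ and $e=0$. Thus $n=0$ and $s$ is a constant multiple of $1$ or $\mathsf e$, as asserted.

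\emph{The case $s=yQ$.} Write $n-5=2j+e$ with $e\in\{0,1\}$. Since $y$ spans $\lambda\otimes N^{-1}$, we may view $Q$ as a holomorphic section on $[\HH_2/\Gamma]$ of
\[
N^r\otimes\lambda\otimes\Lambda^aE\otimes\mathcal A\otimes\Sym^jE,\qquad r=a-b+e-1\in\{-2,0,2\}.
\]
All summands have $k\le2$. By \eqref{chi5}, we reach a contradiction once we show that $Q$ vanishes on $D$. This holds if $a=0$, since then $\epsilon\Wc\subset\epsilon\Wc'$. It holds if $r=2$, by Theorem \ref{vanishing}(b).

There remains $r=0$, with $a=1$ or $(a,b)=(2,1)$. In the second case, identify $\Lambda^2E\otimes E^\vee$ with $E$. In both cases $Q$ is then a section of $\lambda\otimes E\otimes\mathcal B$, where $\mathcal B$ is $\mathcal A\otimes\Sym^jE$ or $\Sym^jE$. By \eqref{frame}, its restriction to $D$ lies in $\lambda\otimes\omega_2\otimes\mathcal B$. The bundle has positive total degree in $E$, so it has no trivial summand. Theorem \ref{vanishing}(a) now puts $Q$ in the summand with $k=2$, that is,
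\[
Q=\omega_1\otimes\omega_2R-\omega_2\otimes\omega_1R
\]
for a polynomial $R$ in $\omega_1,\omega_2$. The first term vanishes on $D$. Hence so does $R$, and so does $Q$.
\end{proof}

\begin{theorem}\label{estimate}
Let $\Vc$ be a standard bundle on $\Sc_{2,1}^{-,c}$ and let $n\in\Z$. Every nonzero section $s$ of $\Vc\otimes L^n$ over $\Sc_{2,1}^-$ satisfies $\ord s\le n$.
\end{theorem}

\begin{proof}
By \eqref{forget}, the symbol $\bar s$ of $s$ is a section of $\pi^*\Wc\otimes L^{n+i}$, with $\Wc=\Lambda^aF\otimes\Tc$ standard and $i\le1$. Suppose that $\ord s>n$. Then $\ord\bar s\ge n+1\ge n+i$. Lemma \ref{pullback} gives $n=-1$, $i=1$ and $a\le1$. But for $n=-1$, Lemma \ref{fiber}(b) gives $\Vc=\Lambda^3F$, so that $a=2$.
\end{proof}

\section{Curves with Elliptic Tails}

Let $g\ge3$. We single out one irreducible boundary divisor $\Delta_*$ in each component. In $\Sc_g^{-,c}$ it is the image of $\Sc_{1,1}^{-}\times\Sc_{g-1,1}^{+,c}$. In $\Sc_g^{+,c}$ it is the image of $\Sc_{2,1}^{+,c}\times\Sc_{g-2,1}^{+,c}$.

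\begin{theorem}\label{nocusp}
A section of a standard bundle on $\Sc_g^\pm$ that vanishes along $\Delta_*$ is zero.
\end{theorem}

We use the following fact about Laurent expansions. Suppose that a connected boundary stratum is cut out by branches $t_1,\dots,t_r$, and expand a section with poles along the boundary as $\sum c_\alpha t^\alpha$. If $\alpha$ is minimal among the exponents that occur, for the componentwise order, then the term $c_\alpha t^\alpha$ is independent of frames and coordinates. It defines a nonzero section on the stratum, twisted by the corresponding powers of the conormal bundles, and has poles only along deeper strata.

Let $\sigma\ne0$ be a section of a standard bundle $\Vc$. Consider the stratum $Z$ of curves that consist of $g$ elliptic tails attached to a rational curve at points $x_1,\dots,x_g$. In the odd component, take tail $1$ odd and the others even. In the even component, take tails $1$ and $2$ odd and the others even. Let $\epsilon_l$ smooth the $l$-th node, and let $M$ be the least total degree of $\sigma$ in $\epsilon_1,\dots,\epsilon_g$. Fix a monomial $\prod\epsilon_l^{m_l}$ of degree $M$ with coefficient $\Phi\ne0$.

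For $g\ge4$, let $D_{ij}$ be the boundary divisor of $Z$ on which $x_i$ and $x_j$ have collided. Let $t$ smooth the new node, and let $n_{ij}$ be the order of $\Phi$ in $t$.

\begin{lemma}\label{collision}
Let tail $i$ be odd and tail $j$ even. If $g\ge4$, then $n_{ij}\ge m_i+m_j$. If $g=3$ and $l$ is the third index, then $m_l\ge m_i+m_j$.
\end{lemma}

\begin{proof}
Let $g\ge4$. Near a general point of $D_{ij}$, expand $\sigma$ in $t$ and the $\epsilon_l$ with $l\ne i,j$. The exponent $(n_{ij},(m_l))$ occurs, so we may choose a minimal exponent $(n',(m_l'))$ less than or equal to it. Its coefficient $s$ is a nonzero section on the stratum
\[
\Sc_{2,1}^-\times\Sc_{0,g-1}\times\prod_{l\ne i,j}\Sc_{1,1}.
\]
By the definition of $M$, every monomial in $\epsilon_i,\epsilon_j$ that occurs in $s$ has degree at least
\[
M-\sum_{l\ne i,j}m'_l\ \ge\ m_i+m_j .
\]
Fix a general point of all factors but the first. By \eqref{glue}, the symbol of $s$ is then a nonzero section on $\Sc_{2,1}^-$ of a standard bundle tensored with $L^{n'}$. Theorem \ref{estimate} gives $m_i+m_j\le n'\le n_{ij}$.

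For $g=3$, apply the same argument to the leading coefficient of $\sigma$ along $\epsilon_l=0$. It has order $n'\le m_l$, and its monomials in $\epsilon_i,\epsilon_j$ have degree at least $M-n'\ge m_i+m_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nocusp}]
Suppose that $\sigma\ne0$ vanishes along $\Delta_*$. In the odd component this gives $m_1>0$. In the even component it gives $n_{12}>0$ if $g\ge4$, and $m_3>0$ if $g=3$.

Let $g=3$. In the odd component, Lemma \ref{collision} gives $m_3\ge m_1+m_2$ and $m_2\ge m_1+m_3$, so $m_1\le0$. In the even component it gives $m_2\ge m_1+m_3$ and $m_1\ge m_2+m_3$, so $m_3\le0$. Both are contradictions.

Let $g\ge4$. In the even component, number the odd tails so that $m_1\ge m_2$. Fix general tails and general points $x_2,\dots,x_g$, and let $x=x_1$ move over $\mathbb P^1$. This family meets the boundary of $Z$ only at the divisors $D_{1j}$, where $x-x_j$ is a unit times $t^2$. By \eqref{glue} and \eqref{forget}, the graded pieces of $\Vc$ on the family are line bundles $L_1^r$ with $-2\le r\le1$. So the symbol of $\Phi$ is a nonzero meromorphic section of
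\[
L_1^{m_1+r}\otimes\bigotimes_{j\ge2}L_j^{m_j}.
\]

Away from the points $x_j$, we have $L_1=\Oc_{\mathbb P^1}(-1)$, and $L_j$ is trivialized by a fixed spinor at $x_j$. At $D_{1j}$, both $\sqrt{dx}$ and this spinor vanish to order one in $t$. The symbol is therefore a rational section of $\Oc_{\mathbb P^1}(-m_1-r)$, regular away from the $x_j$. Its orders $o_j\in\Z$ at these points satisfy
\begin{equation}\label{count}
2o_j+m_1+m_j+r\ge n_{1j},\qquad \sum_{j\ge2}o_j\le-m_1-r .
\end{equation}
If tail $j$ is even, Lemma \ref{collision} gives $2o_j\ge-r$. Thus $o_j\ge0$, and $o_j\ge1$ if $r<0$. There are at least two even tails, so the sum $o$ of their orders satisfies $o\ge\max(0,-r)$.

In the odd component, \eqref{count} now gives $m_1\le-r-o\le0$. In the even component it gives
\[
n_{12}\le2o_2+2m_1+r\le-r-2o\le0 .
\]
Again both are contradictions.
\end{proof}

\section{Functions and Automorphisms}

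\subsection{Holomorphic functions}

Put $\mu=\det F(\Delta)$ and, for $g\ge2$,
\[
H_g^\pm=H^0(\Sc_g^{\pm,c},\mu).
\]
For $g\ge3$, Proposition \ref{poles} shows that this is the space of all holomorphic sections of $\det F$ on $\Sc_g^\pm$. By \eqref{glue}, the restriction of $\mu$ to a boundary divisor is the exterior product of the bundles $\det F\otimes L^{-1}(\Delta)$ on its sides. On a side of genus at least two this bundle is $\pi^*\mu$. On an odd elliptic side it is $\lambda$, which has no sections because of the elliptic involution.

\begin{lemma}\label{restrict}
For $g\ge3$, a section of $\mu$ or $\mu\otimes T$ on $\Sc_g^{\pm,c}$ whose restriction to $\Delta_*$ vanishes is zero.
\end{lemma}

\begin{proof}
Such a section is regular along $\Delta_*$ as a section of $\det F$ or $\det F\otimes T$. The automorphism $-1$ of the spin structure on one side acts on these bundles by $-1$, since $F_1$ has odd rank. So the section vanishes along $\Delta_*$ in these bundles too, and Theorem \ref{nocusp} applies.
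\end{proof}

We now identify $\mu$ on the even component. By \cite[Theorem B]{FKP}, the canonical bundle of supermoduli space is $\Ber_1^5(-2\Delta)$ over curves of compact type, where $\Ber_1$ is the Berezinian of the cohomology of the structure sheaf. Mumford's isomorphism \cite{mumford} gives $\det T^\vee\cong\lambda^{13}(-2\Delta)$, so the canonical bundle restricts to $\lambda^{13}(-3\Delta)\otimes\det F^{-1}$ on $\Sc_g^{+,c}$. The bundle $\Ber_1$ restricts to $\lambda\otimes\det R\Gamma(\Lc)^{-1}=\lambda(\Theta)$, where $\Theta$ is the divisor of the theta constant $\theta$. Since $\theta^8$ is a section of $\lambda^4$, we obtain
\[
\mu\cong\lambda^8(-5\Theta)\cong\lambda^4(3\Theta).
\]
Thus $H_g^+$ is the space of meromorphic forms $f$ of weight $4$ for which $\theta^3f$ is holomorphic. We name each section by the product $\theta^3f$.

\begin{proposition}\label{top}
For $g\ge2$ we have $H_g^-=0$, and $H_g^+$ has the basis $\theta^{11}$, $\theta^3\Theta_{E_8}$. No nonzero element of $H_g^+$ vanishes on the divisor of curves with an even elliptic tail.
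\end{proposition}

\begin{proof}
An element of $H_g^-$ vanishes on the divisor of curves with an odd elliptic tail. For $g\ge3$ it is zero by Lemma \ref{restrict}. For $g=2$, \eqref{frame} gives $\mu=\lambda\otimes N^2(2\Delta)$. Orders of sections of $\lambda\otimes N^2$ along $\Delta$ are even, so the element is a holomorphic section of $\lambda\otimes N^2$. It is zero by Theorem \ref{vanishing}(b).

For $H_2^+$, take the characteristic that is odd in both variables. Its stabilizer contains $\SL_2(\Z)^2$. The divisor of $\theta$ on $\HH_2$ is the orbit of $\{\tau_{12}=0\}$ under the stabilizer, and
\[
\theta=c\,\eta(\tau_1)^3\eta(\tau_2)^3\,\tau_{12}+\cdots,\qquad c\ne0 .
\]
Let $f_r(\tau_1,\tau_2)\tau_{12}^r$ be the leading term of $f$, where $r\ge-3$. Then $f_r$ has weight $4+r$ and level one in each variable. By the Koecher principle for $\theta^3f$, the product $\eta(\tau_1)^9\eta(\tau_2)^9f_r$ is bounded at infinity, so $f_r$ is holomorphic at the cusps. There are no forms of weight $1$, $2$ or $3$, so $r\ge0$. After subtracting a multiple of $\Theta_{E_8}$ we have $f=0$ or $r>0$. In the latter case $f_r$ is a cusp form, so $r\ge8$. Then $f/\theta^8$ is holomorphic of weight zero, hence constant.

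For any $g$, restrict $f$ to the curves with $g$ even elliptic tails attached to a stable rational curve; for $g=2$, use two even elliptic curves meeting at a node. The moduli space of the rational part is complete and $\lambda$ is trivial on it. We therefore get a symmetric function $\bar f(\tau_1,\dots,\tau_g)$. For $f=\theta^8$ and $f=\Theta_{E_8}$ this function is $u^{\otimes g}$ and $v^{\otimes g}$, where the genus one forms $u=\theta^8$ and $v=E_4$ are linearly independent.

Now argue by induction on $g\ge3$. Lemma \ref{restrict} embeds $H_g^+$ in $H_2^+\otimes H_{g-2}^+$, where $H_1^+$ means the sections of $\lambda^4$ on $\Sc_{1,1}^+$. So $f\mapsto\bar f$ is injective, and
\[
\bar f=u\otimes u\otimes A+v\otimes v\otimes B .
\]
By symmetry, $\bar f$ is a tensor in $u$ and $v$ in which no monomial contains both letters. It is therefore a combination of $u^{\otimes g}$ and $v^{\otimes g}$. The last assertion follows from the injectivity of $f\mapsto\bar f$.
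\end{proof}

\begin{proposition}\label{regular}
For $g\ge3$, a standard bundle of positive degree has no nonzero sections on $\Sc_g^{\pm,c}$.
\end{proposition}

\begin{proof}
We use induction on $g$. We may assume that $\Lambda^kF$ has no sections on $\Sc_\gamma^{+,c}$ for $k>0$ and $2\le\gamma<g$. Indeed, for $\gamma=2$ only $\det F$ has to be considered, and its sections are the elements of $H_2^+$ that vanish on $\Delta$.

It follows that standard bundles of positive degree have no sections on $\Sc_{\gamma,1}^{+,c}$. For by Lemma \ref{fiber}(c), such a section is generically $\pi^*\sigma$ or $\pi^*\sigma\wedge\mathsf e$, with $\sigma$ a rational section of $\Lambda^kF$ and $k>0$. Both expressions embed $\pi^*\Lambda^kF$ as a subbundle, so $\sigma$ is regular and hence zero. The same conclusion holds on $\Sc_{1,1}^\pm$, where the only positive degree is $1$.

On $\Delta_*$, the graded pieces of a standard bundle are exterior products of standard bundles on the two sides, and degrees add. So a section of positive degree vanishes on $\Delta_*$. It is zero by Theorem \ref{nocusp}.
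\end{proof}

\begin{theorem}\label{functions}
Let $g\ge3$. Every holomorphic function on $\M_g^-$ is constant, and
\[
H^0(\M_g^+,\Oc)=\C\oplus\C\,\theta^{11}\oplus\C\,\theta^3\Theta_{E_8}\cong\C[x,y]/(x,y)^2 .
\]
The two nonconstant basis elements lie in $\Jc^{2g-2}=\det F$.
\end{theorem}

\begin{proof}
Holomorphic functions on $\Sc_g^\pm$ are constant, by the extension argument in Proposition \ref{poles}. By Propositions \ref{poles} and \ref{regular} and parity, $\Lambda^kF$ has no holomorphic sections on $\Sc_g^\pm$ for $0<k<2g-2$. By \eqref{graded}, every function is thus a constant plus a section of the ideal $\Jc^{2g-2}$. Proposition \ref{top} lists these sections.
\end{proof}

The super Mumford form trivializes $K_{\M_g}\otimes\Ber_1^{-5}$, where $K_{\M_g}$ is the canonical bundle. So we obtain all holomorphic sections of this bundle.

\begin{corollary}
For $g\ge3$, holomorphy determines the super Mumford form on $\M_g^-$ up to a constant. On $\M_g^+$ it leaves exactly two further parameters.
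\end{corollary}

\begin{remark}\label{covers}
On $\Sc_4^-$, the inclusion $N\otimes E\subset F$, with $N=H^0(C,\Lc)$, gives a nonzero map $N^4\otimes\lambda\to\Lambda^4F$. The gradient of the odd theta function shows that $N^4\otimes\lambda$ is a torsion line bundle. So $\Lambda^4F$ acquires a section on a finite \'etale cover of $\Sc_4^-$, although it has none on $\Sc_4^-$ itself.
\end{remark}

\subsection{Vector fields and automorphisms}

\begin{proposition}\label{fields}
Let $g\ge3$. The only holomorphic sections on $\Sc_g^\pm$ of the bundles $\Lambda^kF\otimes T$ and $\Lambda^kF\otimes F^\vee$ are the constant multiples of $\mathsf e$.
\end{proposition}

\begin{proof}
By Propositions \ref{poles} and \ref{regular} and parity, only four bundles remain.

\emph{The bundles $T$ and $\det F\otimes T$.} A section extends to a section $\xi$ of $\mathcal N\otimes T$ on $\Sc_g^{\pm,c}$, where $\mathcal N$ is $\Oc$ or $\mu$. For a boundary divisor $\Delta'$, let $\mathcal K_{\Delta'}\subset T|_{\Delta'}$ be the common kernel of the projections to the sides of genus at least two. It is spanned by $\epsilon\partial_\epsilon$ and, if there is an elliptic side, by the deformation of that side. By Lemma \ref{fiber}(a) and Proposition \ref{poles}, $\xi|_{\Delta'}$ lies in $\mathcal N\otimes\mathcal K_{\Delta'}$.

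The divisor $\Delta_*$ has an even side of genus $\gamma\ge2$. Split an even elliptic tail off this side, and let $\Delta'$ be the branch of $\Delta$ belonging to the new node. Then $\mathcal K_{\Delta_*}\cap\mathcal K_{\Delta'}=0$, so $\xi$ vanishes on $\Delta_*\cap\Delta'$. Fix the other side of $\Delta_*$, so that $\mathcal K_{\Delta_*}$ has trivial graded pieces. If $\xi$ did not vanish on this slice, its symbol would be the pullback of a nonzero section of $\mathcal N$ on $\Sc_\gamma^{+,c}$ vanishing on the divisor of even elliptic tails. No such section exists: sections of $\Oc$ are constant, and Proposition \ref{top} covers $\mu$. Thus $\xi|_{\Delta_*}=0$, and $\xi=0$ by Theorem \ref{nocusp} or Lemma \ref{restrict}.

\emph{The bundle $\Lambda^{2g-3}F\otimes F^\vee$.} A section extends to a section $\xi$ of $\mu\otimes F^\vee\otimes F^\vee$. By Proposition \ref{poles}, $\xi$ vanishes on every boundary divisor without an elliptic side. On a divisor whose first side is elliptic, it lies in the line bundle $\mu\otimes F_1^\vee\otimes F_1^\vee$. Fixing the elliptic tail gives an element of $H_{g-1}^\pm$. Where a second tail splits off, $\xi$ lies in two different lines and so vanishes. By Proposition \ref{top}, this element is zero. The original section therefore has no poles, and it is zero by Proposition \ref{regular}.

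\emph{The bundle $F\otimes F^\vee$.} An endomorphism $\alpha$ of $F$ extends to $\Sc_g^{\pm,c}$ and has constant eigenvalues. On a boundary divisor it commutes with the automorphisms $-1$ of the sides, so it preserves $F_1$ and $F_2$. It is a scalar on each of them, by Lemma \ref{fiber}(a) or because the rank is one. At a curve with $g\ge3$ elliptic tails, $\alpha$ is thus a scalar on the complement of the summand of each tail, and so it is a scalar $a$. All eigenvalues equal $a$, so $\alpha-a$ vanishes on $\Delta_*$. By Theorem \ref{nocusp}, $\alpha=a$.
\end{proof}

Let $\mathrm{Mod}_g^\pm$ be the stabilizer of a spin structure in the mapping class group. The stack $\Sc_g^\pm$ is a $\mu_2$-gerbe over the orbifold quotient of Teichm\"uller space by $\mathrm{Mod}_g^\pm$. Any character $\chi\colon\mathrm{Mod}_g^\pm\to\{\pm1\}$, viewed as a line bundle, gives an automorphism $\Lc\mapsto\Lc\otimes\chi$ of this gerbe. We must show that these do not lift to $\M_g^\pm$.

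\begin{lemma}\label{twist}
If $g\ge3$ and $F\cong F\otimes\chi$ holomorphically, then the character $\chi$ is trivial.
\end{lemma}

\begin{proof}
Let $\alpha$ be an isomorphism. By Proposition \ref{fields} we may scale it so that $\alpha^2=1$. A loop around $\epsilon=0$ is the square of a separating Dehn twist, and this twist lies in $\mathrm{Mod}_g^\pm$. So $\chi$ extends over $\Delta$. The proof of Proposition \ref{poles} then shows that $\alpha$ has no poles. Indeed, if $\chi$ is nontrivial on a fiber $C$, none of the twisted graded pieces in Lemma \ref{fiber}(b) has a section.

Now fix an elliptic tail and move its attaching point over a curve $C$ of genus $g-1$. Then $F|_C=\Oc\oplus F_2$. By Lemma \ref{fiber}(a), $F_2$ is simple of rank $2g-3$ and has no nonzero maps to $\Oc$. The Krull--Schmidt theorem gives $\chi|_C\cong\Oc$. So $\alpha|_C$ is block triangular with diagonal blocks $\pm1$, and its trace $\pm1\pm(2g-3)$ is nonzero. Thus $\operatorname{tr}\alpha$ is a section of $\chi$ whose square is a nonzero constant, and $\chi$ is trivial.
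\end{proof}

\begin{theorem}\label{royden}
Let $g\ge3$. Every holomorphic vector field on $\M_g^\pm$ is zero, and every holomorphic automorphism of $\M_g^\pm$ is isomorphic to the identity.
\end{theorem}

\begin{proof}
The holomorphic primary obstruction $\omega\in H^1(\Sc_g^\pm,\Lambda^2F\otimes T)$ to splitting is nonzero. This is proved in \cite{DW} for $g\ge5$ and in \cite[Theorem 1.1]{CDN} for all $g\ge3$.

By \eqref{graded} and Proposition \ref{fields}, a nonzero vector field can be scaled to have leading term $\mathsf e$. It then acts on $\Jc^k/\Jc^{k+1}$ by $k$, and its eigenspaces split the structure sheaf. This contradicts $\omega\ne0$.

Let $\varphi$ be an automorphism. It induces an automorphism of the orbifold under the gerbe $\Sc_g^\pm$, which lifts to a biholomorphism of Teichm\"uller space normalizing $\mathrm{Mod}_g^\pm$. By Royden's theorem \cite{royden}, this lift is a mapping class. The group $\mathrm{Mod}_g^\pm$ fixes only one spin structure, because the orthogonal group has no nonzero fixed vector in $H^1(C,\Z/2)$. So it is its own normalizer, and the automorphism of the orbifold is trivial.

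It follows that $\varphi$ acts on $\Sc_g^\pm$ by $\Lc\mapsto\Lc\otimes\chi$ for some $\chi$. Its differential gives $F\otimes\chi\cong F$, so $\chi$ is trivial by Lemma \ref{twist}. We may therefore regard $\varphi$ as an automorphism of the structure sheaf that is the identity modulo $\Jc$. By Proposition \ref{fields}, it acts on $F$ by a scalar $a$. Naturality of the obstruction gives $a^2\omega=\omega$, so $a=\pm1$. Changing the identification of $\varphi|_{\Sc_g^\pm}$ with the identity by the automorphism $-1$ of $\Lc$, we may assume that $a=1$. Then $\varphi$ is unipotent, and $\log\varphi$ is a holomorphic vector field. It is zero by the first part.
\end{proof}

Finally, let $\M_{g,1}^+$ be the even supermoduli space with one Neveu--Schwarz puncture.

\begin{corollary}\label{punctured}
For $g\ge3$, the holomorphic vector fields on $\M_{g,1}^+$ form a two-dimensional space, spanned by $\theta^{11}\wedge\mathsf e$ and $\theta^3\Theta_{E_8}\wedge\mathsf e$. They integrate to a faithful action of $\C^2$.
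\end{corollary}

\begin{proof}
By Lemma \ref{fiber}(c), the leading term of a vector field is $\pi^*\sigma\wedge\mathsf e$ for a holomorphic section $\sigma$ of some $\Lambda^kF$ on $\Sc_g^+$. So $\sigma$ is constant or lies in $H_g^+$. A nonzero constant would split $\M_{g,1}^+$, which is not projected \cite{DW}. For $\sigma\in H_g^+$, the term $\pi^*\sigma\wedge\mathsf e$ lies in the last step $\Jc^{2g-1}\Tc_\M$ of the filtration, so it is itself a vector field $\xi$. Any two such fields compose to zero, and $\xi\mapsto1+\xi$ is the required action.
\end{proof}

\begin{thebibliography}{CvdG15}

\bibitem[Art13]{arthur} J. Arthur, \emph{The endoscopic classification of representations: orthogonal and symplectic groups}, Amer. Math. Soc. Colloq. Publ. 61, 2013.

\bibitem[CDN26]{CDN} M. Corr\^ea, R. Donagi, and S. Noja, \emph{Supermoduli spaces are non-projected in every genus $g\ge3$}, arXiv:2610.00490.

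\bibitem[CN26]{CN} M. Corr\^ea and S. Noja, \emph{Compactified supermoduli space is almost never projected}, arXiv:2606.06733.

\bibitem[CV19]{CV} G. Codogni and F. Viviani, \emph{Moduli and periods of supersymmetric curves}, Adv. Theor. Math. Phys. 23 (2019), 345--402.

\bibitem[CvdG15]{CvdG} F. Cl\'ery and G. van der Geer, \emph{Constructing vector-valued Siegel modular forms from scalar-valued Siegel modular forms}, Pure Appl. Math. Q. 11 (2015); arXiv:1409.7176.

\bibitem[DN26]{DN} R. Donagi and S. Noja, \emph{Genus 4 supermoduli space is not projected}, arXiv:2608.24996.

\bibitem[DO23]{DO} R. Donagi and N. Ott, \emph{Supermoduli space with Ramond punctures is not projected}, arXiv:2308.07957.

\bibitem[DW15]{DW} R. Donagi and E. Witten, \emph{Supermoduli space is not projected}, Proc. Sympos. Pure Math. 90 (2015), 19--71.

\bibitem[EH87]{EH} D. Eisenbud and J. Harris, \emph{The Kodaira dimension of the moduli space of curves of genus $\ge23$}, Invent. Math. 90 (1987), 359--387.

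\bibitem[EZ85]{EZ} M. Eichler and D. Zagier, \emph{The theory of Jacobi forms}, Progr. Math. 55, Birkh\"auser, 1985.

\bibitem[FKP23]{FKP} G. Felder, D. Kazhdan, and A. Polishchuk, \emph{The moduli space of stable supercurves and its canonical line bundle}, Amer. J. Math. 145 (2023); arXiv:2006.13271.

\bibitem[Fre79]{freitag} E. Freitag, \emph{Ein Verschwindungssatz f\"ur automorphe Formen zur Siegelschen Modulgruppe}, Math. Z. 165 (1979), 11--18.

\bibitem[GI18]{GI1} W. T. Gan and A. Ichino, \emph{The Shimura--Waldspurger correspondence for $\mathrm{Mp}_{2n}$}, Ann. of Math. 188 (2018), 965--1016.

\bibitem[GI21]{GI2} W. T. Gan and A. Ichino, \emph{The automorphic discrete spectrum of $\mathrm{Mp}_4$}, Int. Math. Res. Not. (2021).

\bibitem[GSM23]{GSM} S. Grushevsky and R. Salvati Manni, \emph{Moduli of abelian varieties near the locus of products of elliptic curves}, arXiv:2307.05238.

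\bibitem[IS07]{IS} T. Ibukiyama and N.-P. Skoruppa, \emph{A vanishing theorem for Siegel modular forms of weight one}, Abh. Math. Sem. Univ. Hamburg 77 (2007), 229--235.

\bibitem[Jar98]{jarvis} T. J. Jarvis, \emph{Torsion-free sheaves and moduli of generalized spin curves}, Compositio Math. 110 (1998), 291--333.

\bibitem[Mum77]{mumford} D. Mumford, \emph{Stability of projective varieties}, Enseign. Math. 23 (1977), 39--110.

\bibitem[OV23]{OV} N. Ott and A. A. Voronov, \emph{The supermoduli space of genus zero super Riemann surfaces with Ramond punctures}, J. Geom. Phys. 185 (2023); arXiv:1910.05655.

\bibitem[Roy71]{royden} H. L. Royden, \emph{Automorphisms and isometries of Teichm\"uller space}, Ann. of Math. Stud. 66 (1971), 369--383.

\bibitem[Vor88]{voronov} A. A. Voronov, \emph{A formula for Mumford measure in superstring theory}, Funct. Anal. Appl. 22 (1988), 139--140.

\bibitem[Wit12]{witten-notes} E. Witten, \emph{Notes on super Riemann surfaces and their moduli}, arXiv:1209.2459.

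\bibitem[Wit15]{witten-measures} E. Witten, \emph{Notes on holomorphic string and superstring theory measures of low genus}, Contemp. Math. 644 (2015), 307--359.

\end{thebibliography}

\end{document}
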